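\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}\newcommand{\les}{\lesssim}
\newcommand{\mc}{\mathcal}\newcommand{\n}{\mathfrak n}
\newcommand{\bj}{\mathbf j}\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title{Finite time blow-up for the defocusing fractional nonlinear
Schr\"odinger equation in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that smooth, finite energy solutions of
$i\p_tu=(-\Delta)^{\alpha/2}u+|u|^{p-1}u$ on $\R^d$ can become unbounded in
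finite time, for every $d\ge2$, every $\frac{2d}{d+1}<\alpha<2$ and every
sufficiently large odd $p$.
\end{abstract}
\tableofcontents

\section{Introduction}

\subsection{Historical Background}

This paper concerns the defocusing fractional Schr\"odinger equation
\begin{equation}\label{fnls}
i\p_tu=(-\Delta)^{\alpha/2}u+|u|^{p-1}u,\qquad x\in\R^d,\quad 1<\alpha<2,
\end{equation}
with $p$ odd. It arises in fractional quantum mechanics \cite{Las} and from
lattices with long range interactions \cite{KLS}. The flow preserves the $L^2$
norm and the energy
\[
\frac12\int|(-\Delta)^{\alpha/4}u|^2+\frac1{p+1}\int|u|^{p+1}.
\]
Scaling leaves $\dot H^{s_c}$ invariant for $s_c=\frac d2-\frac\alpha{p-1}$, so
the problem is energy supercritical when $p>\frac{d+\alpha}{d-\alpha}$. We ask
whether smooth solutions are global in this regime.

For the local theory see \cite{HS}. Guo--Sire--Wang--Zhao \cite{GSWZ} proved
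global existence and scattering for radial solutions of the energy critical
problem, in a range of $(d,\alpha)$. For the focusing sign,
Boulenger--Himmelsbach--Lenzmann \cite{BHL} proved blow-up by a virial argument,
which has the wrong sign for \eqref{fnls}. The defocusing supercritical problem
was explored numerically in \cite{KSM}. Klein--Sparber \cite{KS} then found
numerical evidence of singularities for $d=1$ and small $\alpha$. We know of no
earlier proof of blow-up for \eqref{fnls}.

Much more is known for $\alpha=2$, where global regularity was conjectured in
\cite{Bou}. Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} disproved the
conjecture for four pairs $(d,p)$ with $d\ge5$. They used the Madelung transform
to treat the equation as a perturbation of an imploding compressible flow.
Blow-up at the scaling rate was obtained recently by
Buck--Carballeira--G\'omez-Serrano--Shi \cite{BCGS} for
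$(d,p)=(3,27),(4,9),(5,7)$, with computer assistance, and in \cite{OAI} on
$\mathbb T^{12}$ for a large power. The approaches of \cite{MRRS,BCGS} rely on
locality. For $\alpha<2$ no exact Madelung system is known \cite{KS}, and the
equation for a self-similar profile is not an ODE.

Our singularity is a \emph{collapsing cavity}: a fluid fills an empty ball in
finite time. For the Euler equations such flows go back to Hunter \cite{Hun};
see also \cite{Laz,JT,Kim}.

\subsection{Main result}

We answer the question in the negative for $\frac{2d}{d+1}<\alpha<2$ and large
$p$, in every dimension $d\ge2$ (\textbf{Theorem \ref{main}}). In particular,
blow-up occurs:
\begin{enumerate}
\item in $\R^2$ for all $\frac43<\alpha<2$, although for $\alpha=2$ the planar
equation is globally regular for every $p$;
\item in $\R^3$ for all $\frac32<\alpha<2$.
\end{enumerate}
The proof is not computer-assisted. Nonlocality creates two difficulties. We
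need an energy estimate near a vacuum boundary without the help of hydrodynamic
identities. We must also prevent the far field from forcing the singular point
through the kernel of $(-\Delta)^{\alpha/2}$.

\subsection{Setup of the problem}

Let $p=2m+1$. After a dilation, \eqref{fnls} becomes
\begin{equation}\label{eq}
i\p_tu=Au+N(u),\qquad A=\omega(D),\quad\omega(\xi)=|\xi|^\alpha/\alpha,\quad
N(u)=|u|^{2m}u.
\end{equation}
We place the singularity at $(t,x)=(0,0)$ and write $\tau=-t$, $r=|x|$,
$q=\frac\alpha{\alpha-1}$. If $u=ae^{i\phi}$ oscillates rapidly and $f=a^{2m}$,
then to leading order
\begin{equation}\label{euler}
\p_t\phi+\omega(\nabla\phi)+f=0,\qquad \p_tf+v\cdot\nabla f+mf\dv v=0,\qquad
v=\nabla\omega(\nabla\phi).
\end{equation}
Given $\lambda>0$, set
\[
b=1+\lambda,\quad\kappa=\frac\lambda{\alpha-1},\quad
\gamma=\frac{\kappa\alpha}{2m},\quad R=\tau^{1/b},\quad y=1-\frac\tau{r^b}.
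\]
Thus $\kappa\alpha=q\lambda=b+\kappa-1$. The wall of the cavity is $y=0$, that
is $r=R$, and the final time is $y=1$. We look for solutions of \eqref{euler}
of the form
\begin{equation}\label{ansatz}
\phi_0=r^{1-\kappa}\Phi(y),\qquad-\p_r\phi_0=r^{-\kappa}K(y),\qquad
f_0=r^{-\kappa\alpha}yF(y),
\end{equation}
and we put
\[
P=1-b(1-y)K^{\alpha-1},\qquad\mathsf c=(\alpha-1)b^2(1-y)^2K^{\alpha-2},\qquad
\Gamma=P^2-myF\mathsf c .
\]
In units of $r/(b\tau)$, $P$ is the speed of the fluid relative to the level
sets of $y$, and $(myF\mathsf c)^{1/2}$ is the speed of sound.

\begin{prop}[Profile]\label{profile}
Let $d\ge2$, $\frac{2d}{d+1}<\alpha<2$, and let $m\ge2$ be large. For some
$\lambda$ with $1<\kappa<d/\alpha$, \eqref{euler} has a solution \eqref{ansatz}
with $\Phi,K,F$ analytic near $[0,1]$, $K,F>0$ and $P(0)=0$. The function
$\Gamma$ has exactly one zero $y_s$ in $(0,1]$. This zero is simple, $y_s<1$,
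and $P(y_s)>0$.
\end{prop}

\begin{theorem}\label{main}
Let $d\ge2$ and $\frac{2d}{d+1}<\alpha<2$. There is $p_0$ such that, for every
odd $p\ge p_0$, equation \eqref{eq} has a radial solution
$u\in C([-\tau_0,0);H^\infty(\R^d))$ with
\[
\|u(t)\|_{L^\infty}\approx|t|^{-\frac{\kappa\alpha}{b(p-1)}}\qquad
\text{as }t\to0^-.
\]
Moreover, $R^{\kappa\alpha}|u(t,Rx)|^{p-1}$ converges locally uniformly, to $0$
for $|x|\le1$ and to $f_0(-1,x)$ for $|x|\ge1$.
\end{theorem}

\begin{remark}
Since $\kappa\alpha>b$, the growth is faster than the scaling rate
$|t|^{-1/(p-1)}$. Global well-posedness fails in every $H^s$ with $s>d/2$.
\end{remark}

\begin{remark}
The lower bound on $\alpha$ and the size of $p$ are used only for Proposition
\ref{profile}. Given such a profile, the proof works for $1<\alpha<2$ and
$m\ge2$. We do not treat $\alpha\le\frac{2d}{d+1}$ or small supercritical $p$,
and we make no claim about stability forward in time.
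\end{remark}

\subsection{Structure of the proof of Theorem \ref{main}}

We build an approximate solution and then solve backward from the singular
time, as in \cite{Mer}.

\begin{prop}[Approximate solution]\label{approx}
There is a radial $u_a\in C^\infty([-\tau_0,0);H^\infty)$ with the asymptotics
of Theorem \ref{main} such that, for every $n$,
\[
\|u_a\|_{H^n}+\|\p_tu_a\|_{H^n}\les\tau^{-C_n},\qquad
\|i\p_tu_a-Au_a-N(u_a)\|_{H^n}=O(\tau^\infty).
\]
\end{prop}

\begin{prop}[Linear estimate]\label{linear}
For the $u_a$ constructed below there is $C$ with the following property. If
$z\in C^1([t,t_1];H^\infty)$ is radial, $-\tau_0\le t<t_1<0$, $z(t_1)=0$ and
$i\p_tz=Az+N'(u_a)z+\mc F$, then
\[
\|z(t)\|_{L^2}\les\int_t^{t_1}|t'|^{-C}\|\mc F(t')\|_{H^1}\,dt'.
\]
\end{prop}

The potential $N'(u_a)$ has size $\tau^{-\kappa\alpha/b}\gg\tau^{-1}$, so a
direct $L^2$ estimate would lose an exponential. We use instead a
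pseudodifferential version of the modulated energy \cite{Bre,AC}. The wall of
the cavity is resolved by a layer of Hastings--McLeod type \cite{HM}, as is the
edge of a trapped condensate \cite{GP}. The far field is cancelled by wave
packets whose quadratic interactions have prescribed moments. This step is
related to the local flexibility of fractional operators found in \cite{DSV}.

\subsection{Organization of the paper}

Sections \ref{s:approx} and \ref{s:lin} prove Propositions \ref{approx} and
\ref{linear}. Section \ref{s:nl} deduces the theorem. The Appendix contains the
ODE arguments, including the proof of Proposition \ref{profile}.

\subsection{Notation}

Constants may depend on $d,\alpha,m$, and $\tau_0$ is decreased when needed. We
write $\|\cdot\|$ for the $L^2$ norm and $\langle z,z'\rangle=\Re\int z\bar z'$.
We fix an even $\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and
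set $\chi_+(Y)=\chi(\min(Y,0))$. Bounds $O(r^\infty)$ and $O(\tau^\infty)$
include all derivatives. Asymptotic expansions may be differentiated term by
term. A function is \emph{flat} if it vanishes to infinite order at $x=0$.

\section{The approximate solution}\label{s:approx}

\subsection{The WKB expansion}

Let $\psi(x,x')=\phi(x')-\phi(x)-\nabla\phi(x)\cdot(x'-x)$. We group the
standard expansion of $e^{-i\phi}A(ae^{i\phi})$ by homogeneity in $\phi$:
\[
\sum_\beta\frac{\omega^{(\beta)}(\nabla\phi)}{\beta!}
D_{x'}^\beta\big(a(x')e^{i\psi}\big)\Big|_{x'=x}=\sum_{j\ge0}(-i)^jL_ja .
\]
Here $L_j$ is a real differential operator of order $j$, homogeneous of degree
$\alpha-j$ in $\phi$. We have $L_0=\omega(\nabla\phi)$ and
$2aL_1a=\dv(a^2\nabla\omega(\nabla\phi))$. For radial $a,\phi$ with $\phi_r<0$,
\begin{equation}\label{Lj}
a^{-1}L_ja=|\phi_r|^\alpha|r\phi_r|^{-j}\times\Big(\text{a polynomial in }
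\tfrac{(r\p_r)^ia}a,\ \tfrac{(r\p_r)^i\phi_r}{\phi_r}
\text{ with at most $j$ derivatives per term}\Big).
\end{equation}
The top order part of $L_2$ is $\frac12\omega''\p_r^2$, where
$\omega''=(\alpha-1)|\phi_r|^{\alpha-2}$. Since $A$ is symmetric, $L_{2l+1}$ is
antisymmetric. Lagrange's identity then gives
\begin{equation}\label{flux}
2aL_{2l+1}a=\dv(a^2\bj_l).
\end{equation}
The radial field $\bj_l$ equals $|\phi_r|^{\alpha-1}|r\phi_r|^{-2l}$ times a
polynomial as in \eqref{Lj} with at most $2l$ derivatives.

\begin{lemma}\label{wkb}
Let $c>0$, $\kappa'>1$ and $\varrho^{\kappa'-c}\le s\le\varrho\ll1$. Let $a$ be
supported in $r\les\varrho$. Suppose that, within distance $s$ of its support,
\[
|\nabla\phi|\approx\varrho^{-\kappa'},\qquad
|\p^\beta\nabla\phi|\les\varrho^{-\kappa'}s^{-|\beta|},\qquad
|\p^\beta a|\les\varrho^{-C}s^{-|\beta|}.
\]
Then, for each $n$ and all large $J$,
$\|A(ae^{i\phi})-e^{i\phi}\sum_{j<J}(-i)^jL_ja\|_{H^n(\R^d)}\les\varrho^n$.
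\end{lemma}

\begin{proof}
Cut $a$ into $O((\varrho/s)^d)$ pieces of diameter $s$. After rescaling, each
piece is a WKB state with small parameter $\varrho^{\kappa'}/s\le\varrho^c$. Its
Fourier transform is $O(\varrho^\infty)$ for $|\xi|\ll\varrho^{-\kappa'}$. Hence
$\omega$ can be smoothed there, and the usual stationary phase expansion
applies.
\end{proof}

If $a,\phi$ depend on $t$ and their derivatives are bounded by negative powers
of $\varrho$, interpolation gives the same conclusion for time derivatives.

\subsection{Matching at the wall of the cavity}

Let $Q$ be the solution of $Q''=(Q^{2m}-Y)Q$ given by Lemma \ref{layer}. Set
\[
\eps=\Big(\frac{\mathsf c(0)\,r^{2\kappa-2}}{2F(0)}\Big)^{1/3},\qquad
Y=\frac y\eps,\qquad L=-\log r,\qquad\sigma=\eps\,\n(Y).
\]
Here $\n$ is smooth and nondecreasing, with $\n=1$ for $Y\le0$ and $\n=Y$ for
$Y\ge2$. Let $D_t^0$ be the material derivative of the profile. In the
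coordinates $(L,y)$,
\begin{equation}\label{fields}
r^b\p_t=\p_y,\qquad r\p_r=-\p_L+b(1-y)\p_y,\qquad
r^bD^0_t=P\p_y+K^{\alpha-1}\p_L .
\end{equation}

We use three classes of functions. Below, the $\pi_j$ are polynomials.
\begin{itemize}
\item $\mc I$ consists of smooth functions on $\R$ whose derivatives are
polynomially bounded at $-\infty$ and which have an expansion
$\sum_{j\ge0}Y^{-j/m}\pi_j(\log Y)$ at $+\infty$.
\item $\mc O$ consists of analytic functions on $(0,1]$ with an expansion
$\sum_{j\ge0}\sigma^{j/m}\pi_j(\log\sigma)$ at $0$.
\item $\mc P$ consists of functions on $\{r\ll1,\ Y\ge-3L,\ y\le1\}$ which, for
each $n$, are a finite sum of products $L^lI(Y)O(\sigma)$, with $I\in\mc I$ and
$O\in\mc O$, plus a remainder whose $(\p_L,\sigma\p_y)$ derivatives of all
orders are $O(\eps^n)$.
\end{itemize}
The algebra $\mc P$ is stable under $\p_L$, $\sigma\p_y$ and asymptotic
summation. Its elements are bounded by powers of $L$. Since
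$y-\sigma\in\eps\mc P$, Taylor's formula shows that it contains the analytic
functions of $y$ and of elements of $\eps^{1/m}\mc P$. Because
$\log\sigma-\log\n$ is affine in $L$, removing the leading term of $O$ or of
$I$ gives
\begin{equation}\label{split}
\mc P=\mc I[L]+\sigma^{1/m}\mc P=\mc O[L]+\n^{-1/m}\mc P .
\end{equation}

We take
\[
a=a_0e^B,\qquad a_0=r^{-\gamma}(\eps F(y))^{1/2m}Q(Y),\qquad
\phi=\phi_0+r^{1-\kappa}X.
\]
The real and imaginary parts of the expanded equation are $\mc B=0$ and
$\mc C=0$, where
\[
\mc B=\frac{r^{\kappa\alpha}}\sigma\Big(\phi_t+a^{2m}
+\sum_{l\ge0}(-1)^l\frac{L_{2l}a}a\Big),\qquad
\mc C=\frac{r^b}a\Big(a_t+\sum_{l\ge0}(-1)^lL_{2l+1}a\Big).
\]
For the $B,X$ used below, \eqref{Lj} shows that the terms with index $l\ge1$
lie in $\sigma^{-1}(\eps^3/\sigma^2)^l\mc P=\sigma^{l-1}\n^{-3l}\mc P$. Both
series are therefore defined modulo $O(r^\infty)$.

\begin{lemma}\label{match}
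There are real $B,X$ such that $\mc B,\mc C=O(r^\infty)$ and
\begin{equation}\label{BX}
B\in\eps^{1/m}\mc P,\qquad X=\eps^2X_1(Y)+X^\sharp,\qquad
X^\sharp,\ \p_yX^\sharp\in\eps^{1+1/m}\mc P .
\end{equation}
Here $X_1(0)=0$, and $X_1'\in\n^{-1/m}\mc I$ is a symbol of order $1$ at
$-\infty$.
\end{lemma}

\begin{proof}
For $\nu=0,\frac1m,\frac2m,\dots$ let
\[
\mc G_\nu=\eps^\nu\n^{-1-1/m}\mc P,\qquad
\mc G'_\nu=\sigma^{1/m}\mc G_\nu=\eps^{\nu+1+1/m}\sigma^{-1}\mc P .
\]
Then $\n^{-1/m}\mc G_\nu'=\mc G_{\nu+1/m}$. We move the errors successively
through these classes.

\textbf{Step 1. The initial error.} Let $B=X=0$. By \eqref{euler} and the
choice of $\eps$,
\[
\mc B\in\n^{-1}\big(F(y)(Q^{2m}-Y)-F(0)Q''/Q\big)+\sigma\n^{-3}\mc P
\subset\sigma\n^{-3}\mc P\subset\mc G_0'.
\]
The second equation of \eqref{euler} gives
$a_0^{-1}(\p_t+L_1)a_0=(YQ'/Q-\frac1{2m})D^0_tY/Y$, and $r^bD_t^0Y/Y$ is
analytic in $y$ because $P(0)=0$. Hence, for some constants $c_1,c_2$,
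\begin{equation}\label{C0}
\mc C\in c_1\big(YQ'/Q-\tfrac1{2m}\big)+c_2Q'''/Q+\sigma\n^{-3}\mc P
\subset\mc G_0 .
\end{equation}

\textbf{Step 2. The effect of an increment.} All iterates and increments will
satisfy $B\in\eps^{1/m}\mc P$ and $X,\p_yX\in\sigma\mc G_0\subset\eps\mc P$. Let
$\mc G$ be $\mc G_\nu$ or $\mc G_\nu'$. Add an increment $(\dot B,\dot X)$ with
$\dot B\in\mc G$ and $\dot X,\p_y\dot X\in\sigma\mc G$. By \eqref{Lj} and
\eqref{fields}, $\mc B$ and $\mc C$ change by elements of $\mc G$. Modulo
$\eps^{1/m}\mc G$, the change is given by the linearization at $(a_0,\phi_0)$,
with one exception. The transport term of $\mc C$ contains the product of
$\p_r\dot B$ with the correction of the velocity, and this product lies in
$\mc G_0\cdot\mc G$.

\textbf{Step 3. From $\mc G_\nu$ to $\mc G'_\nu$.} First take
$\dot B=\eps^\nu B_*(L,Y)$ with $B_*\in\n^{-1-1/m}\mc I[L]$. Modulo
$\mc G'_\nu$, it changes $\mc B$ by
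\[
F(0)\eps^\nu\n^{-1}\big(-Q^{-2}\p_Y(Q^2\p_YB_*)+2mQ^{2m}B_*\big).
\]
By \eqref{split} and Lemma \ref{layer}(b) we can achieve $\mc B\in\mc G'_\nu$,
while $\mc C$ stays in $\mc G_\nu$. For $\nu=0$ this correction is not needed.

Next take $\dot X=\eps^{\nu+2}X_*(L,Y)$ with $X_*(L,0)=0$ and
$\p_YX_*\in\n^{-1/m}\mc I[L]$. Then $\dot X\in\sigma^2\mc G_\nu$, so $\mc B$
changes by an element of $\sigma\mc G_\nu$. Modulo $\mc G'_\nu$, $\mc C$
changes by $\frac12\mathsf c(0)\eps^\nu Q^{-2}\p_Y(Q^2\p_YX_*)$. The map
$g\mapsto Q^{-2}\int_{-\infty}^YQ^2g$ sends $\n^{-1-1/m}\mc I$ into
$\n^{-1/m}\mc I$, so we can achieve $\mc C\in\mc G'_\nu$. For $\nu=0$ this
defines $X_1$. By \eqref{C0}, $X_1'$ is a combination of $Y$, $Q''/Q$,
$(Q'/Q)^2$ and $Q^{-2}\int_{-\infty}^YQ^2$. These are symbols of order at most
$1$ at $-\infty$.

\textbf{Step 4. From $\mc G'_\nu$ to $\mc G_{\nu+1/m}$.} By \eqref{split}, both
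errors lie in $\eps^{\nu+1+1/m}\sigma^{-1}\mc O[L]$ modulo $\mc G_{\nu+1/m}$.
Solve the linearization of \eqref{euler} with the opposite sources by Lemma
\ref{acoustic}, and replace $y$ by $\sigma$ in the solution. This is an
increment as in Step 2, with $\mc G=\mc G'_\nu$. For $Y\ge2$ we have
$\sigma=y$, and the linearization at $(a_0,\phi_0)$ differs from that of
\eqref{euler} by terms in $\n^{-3}\mc G$. Terms of $\mc G$ supported in $Y\le2$
lie in $\n^{-1/m}\mc G$, and so does $\mc G_0\cdot\mc G$. Thus the new errors
lie in $\mc G_{\nu+1/m}$.

An asymptotic sum of all increments proves the lemma.
\end{proof}

For a small $r_0$ define $U=\chi(r/r_0)\chi_+(2Y/L)\,ae^{i\phi}$. It is
supported in $r\ge R/2$, has the asymptotics of Theorem \ref{main}, and
satisfies
\begin{equation}\label{Ubound}
|\p_t^j\p_x^\beta U|\les r^{-\gamma-\kappa\alpha j-\kappa|\beta|}.
\end{equation}
Where $Y\le-L/2$ we have $Q\les e^{-cL^{3/2}}=O(r^\infty)$. Decompose $U$
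dyadically in $r\approx\varrho$ and apply Lemma \ref{wkb} with
$s\approx\varrho\eps(\varrho)$. The remainders are summable, so Lemma
\ref{match} gives
\[
E:=i\p_tU-AU-N(U)\in C^\infty([-\tau_0,0];H^\infty).
\]

\subsection{Cancelling the nonlocal tails}

Let $\mc H$ be the closed subspace of radial flat functions in $H^\infty$. We
seek a formal solution $h=\sum h_jt^j/j!$ of $i\p_th=Ah+N(U+h)-N(U)-E$. This
means
\begin{equation}\label{rec}
ih_{j+1}=Ah_j+N_j-E_j,\qquad N_j=\p_t^j\big(N(U+h)-N(U)\big)\big|_{t=0},\quad
E_j=\p_t^jE|_{t=0}.
\end{equation}
Since $U$ is singular, we need every $h_j$ to be flat. However, $A$ does not
preserve flatness, and $E_j$ need not be flat.

\begin{prop}\label{tails}
There is $h_0\in\mc H$ such that $h_j\in\mc H$ for all $j$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{approx}]
Let $h=\sum\chi(t/t_j)h_jt^j/j!\in C^\infty([-\tau_0,0];\mc H)$ be a Borel sum,
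and set $u_a=U+h$. By \eqref{Ubound}, $N(U+h)-N(U)$ is smooth up to $t=0$ with
values in $H^\infty$. The same then holds for the error of $u_a$, and its Taylor
series at $t=0$ vanishes.
\end{proof}

Recall that $Ag(x)=c\,\mathrm{p.v.}\!\int(g(x)-g(x'))|x-x'|^{-d-\alpha}dx'$. For
$g\in\mc H$, the Taylor series of $Ag$ at $0$ is therefore
\[
\sum_n\mc M_n(g)r^{2n},\qquad\mc M_n(g)=c_n\int g\,|x|^{-d-\alpha-2n}dx .
\]
We have $c_n\ne0$ because $\Delta^n|x|^{-d-\alpha}>0$. For $0<\varrho\le1$, let
$\Sigma^\mu_\varrho$ be the space of radial functions, smooth for $x\ne0$, with
\[
|\p^\beta g|\le C_\beta\min(r,\varrho)^{\mu-(\kappa+1)|\beta|}.
\]
Put $\vartheta=\alpha(\kappa+1)$.

\begin{lemma}\label{map}
Let $\mu>0$ and let $g$ be bounded in $\Sigma_\varrho^\mu$. Then, uniformly in
$\varrho$, $|\mc M_n(g)|\les\varrho^{\mu-\alpha-2n}$ for $\alpha+2n<\mu$, and
\[
A_\mu g:=Ag-\chi(r/\varrho)\sum_{\alpha+2n<\mu}\mc M_n(g)r^{2n}
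\quad\text{is bounded in }\Sigma_\varrho^{\mu-\vartheta}.
\]
If $g$ obeys the bounds with $\kappa$ in place of $\kappa+1$, the loss
$\vartheta$ improves to $\vartheta-\alpha$.
\end{lemma}

\begin{proof}
The moment bound is immediate. For $r\ge\varrho/8$, split the integral at
$|x-x'|=\varrho^{\kappa+1}/16$ and use Taylor's formula in the near part. This
gives $O(\varrho^{\mu-\vartheta})$, and the subtracted polynomial is
$O(\varrho^{\mu-\alpha})$.

For $r<\varrho/8$, split $g$ smoothly into parts supported in $|x'|\le r/2$,
$|x'|\approx r$ and $|x'|\ge2r$. The first contributes $O(r^{\mu-\alpha})$. The
second contributes $O(r^{\mu-\vartheta})$, as before. In the third, $A_\mu$
subtracts a Taylor polynomial of the kernel, and the rest is
$O(r^{\mu-\alpha}|\log r|)$. Derivatives are treated in the same way, and the
argument works equally with $\kappa>1$ in place of $\kappa+1$.
\end{proof}

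\begin{proof}[Proof of Proposition \ref{tails}]
\textbf{Step 1. Finitely many conditions at a time.} Let $\sum_nE_{j,n}r^{2n}$
be the Taylor series of $E_j$. We must cancel the defects
$D_{j,n}=\mc M_n(h_j)-E_{j,n}$. Give $(j,n)$ the weight
$\varpi_{j,n}=\alpha+2n+\vartheta j$.

Fix one of these weights, $\varpi$. Let $J$ be the largest $j$ with
$\varpi_{j,0}\le\varpi$. Choose $0<\eta\le\min(1,\gamma)$ so that no weight lies
in $(\varpi,\varpi+\eta]$, and set $\mu_j=\varpi+\eta-\vartheta j$. The
\emph{modified recursion} is \eqref{rec} with
\[
\chi(r/\varrho)\sum_{n:\ \varpi_{j,n}\le\varpi}D_{j,n}r^{2n}
\]
subtracted from the right side. By \eqref{Ubound}, if
$h_i\in\Sigma_1^{\mu_i}$ for $i\le j$, then $N_j\in\Sigma_1^{\mu_{j+1}+\alpha}$.
By Lemma \ref{map}, the modified recursion thus defines continuous maps
$\mc H\ni h_0\mapsto h_j\in\Sigma_1^{\mu_j}$ for $j\le J$.

Call $h_0$ \emph{$\varpi$-admissible} if all defects of weight at most $\varpi$
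vanish. In that case the two recursions agree. So this is a closed condition, it
does not depend on $\varrho$, and it implies admissibility for smaller weights.
We prove the following claim.

\emph{Let $h_0$ be admissible for all weights below $\varpi$. For small
$\varrho$ there is a radial $\delta_0\in C_c^\infty(\R^d\setminus0)$ such that
$h_0+\delta_0$ is $\varpi$-admissible and
$\|\delta_0\|_{H^n}\les\varrho^{(\varpi-\vartheta)/2-(\kappa+1)n}$.}

The claim suffices. Start from $h_0=0$, run through the weights in increasing
order, and choose each $\varrho$ so that the increments are summable in every
$H^n$. The limit is admissible for every weight. Each $h_j$ then lies in every
$\Sigma_1^\mu$, so it is flat, and it lies in $H^\infty$ by \eqref{rec}.

\textbf{Step 2. The controls.} Let $h_j$ be generated from $h_0$ by the
unmodified recursion, with defects $D^0_{j,n}$. Those of weight below $\varpi$
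vanish. One of weight $\varpi$ produces a term $r^{2n}$ with
$2n=\varpi-\alpha-\vartheta j\ge\mu_{j+1}$. Hence $h_j\in\Sigma_1^{\mu_j}$ for
$j\le J$. Let $h_j+\delta_j$ be generated from $h_0+\delta_0$ by the modified
recursion. Then
\begin{equation}\label{drec}
i\delta_{j+1}=A_{\mu_j}\delta_j+\big(N_j[h+\delta]-N_j[h]\big)
-\chi(r/\varrho)\sum_{n:\ \varpi_{j,n}=\varpi}D^0_{j,n}r^{2n}.
\end{equation}

Take radial $g_0,\dots,g_J\in C_c^\infty(\{1<r<2\})$, and a real radial
$\tilde\chi\in C_c^\infty(\{\frac12<r<4\})$ equal to $1$ for $1\le r\le2$. Put
\[
e_l=\exp(il\varrho^{-\kappa-1}r),\qquad
\omega_l=|l|^\alpha\varrho^{-\vartheta}/\alpha,\qquad
2\nu=\varpi-\vartheta+(2m-1)\gamma,\qquad U_0=U|_{t=0},
\]
and define
\[
\delta_0=\varrho^\varpi g_0(x/\varrho)+\sum_{l=1}^J(e_l\psi_l+e_{-l}\psi_{-l}),
\quad\psi_l=\varrho^\nu\tilde\chi(x/\varrho),\quad
\psi_{-l}=\frac{\varrho^{\varpi-\vartheta-\nu}g_l(x/\varrho)}
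{m(m+1)|U_0|^{2m-2}\bar U_0}.
\]
This satisfies the claimed $H^n$ bound. Set $\psi_l=0$ for $|l|>J$. Let
$\mc A^\mu$ denote the families supported in $\varrho/2\le r\le4\varrho$ with
$|\p^\beta\psi|\les\varrho^{\mu-\kappa|\beta|}$. Then $\psi_l\in\mc A^\nu$. If
$J\ge1$, we have $0<\nu\le\varpi-\eta$.

\textbf{Step 3. Propagation.} We show by induction on $j\le J$ that
\begin{equation}\label{form}
\delta_j=\sum_{0<|l|\le2J}e_l\psi_{j,l}
+\varrho^{\varpi-\vartheta j}\big(G_j(x/\varrho)+e^{i\phi}G_j'(x/\varrho)
+e^{2i\phi}G_j''(x/\varrho)\big)+\delta_j^\sharp .
\end{equation}
Here $\psi_{j,l}\in(-i\omega_l)^j\psi_l+\mc A^{\nu+\eta-\vartheta j}$, the
functions $G_j',G_j''$ are bounded in $C_c^\infty(\{\frac12<r<4\})$, the
remainder $\delta_j^\sharp$ is bounded in $\Sigma_\varrho^{\mu_j}$, and
\[
G_0=g_0,\qquad G_j=-i\sum_{l=1}^J(-2il^\alpha/\alpha)^{j-1}g_l\quad(j\ge1).
\]
We call the three parts of \eqref{form} the packets, the slow part and the
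remainder, and go through the terms of \eqref{drec}.

The last term of \eqref{drec} is a remainder. By Lemma \ref{map}, so is
$A_{\mu_j}$ applied to the remainder or to the slow part; for the latter use the
improved loss. The packets have moments $O(\varrho^\infty)$. Lemma \ref{wkb}
with $\kappa'=\kappa+1$ and $s=\varrho^\kappa$ gives
$A_{\mu_j}(e_l\psi_{j,l})\in
e_l(\omega_l\psi_{j,l}+\mc A^{\nu+1-\vartheta(j+1)})$, up to a remainder.

The nonlinear term is a sum of products of $2m+1$ Taylor coefficients of $U$,
$h$, $\delta$ or their conjugates, at least one of which comes from $\delta$.
Each coefficient of index $i$ is bounded in
$\Sigma_\varrho^{-\gamma-\vartheta i}$.
\begin{itemize}
\item A product containing a slow part or a remainder has order at least
$\varpi-\kappa\alpha-\vartheta j\ge\mu_{j+1}$, so it is a remainder. The same
holds for a product containing both a packet and some $h_i$.
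\item The other products contain only $U$ and packets. Those with one packet
have order $\nu+\alpha-\vartheta(j+1)$ and go into $\psi_{j+1,l}$. Those with at
least three have order at least $\varpi+\nu+\gamma-\vartheta(j+1)$ and are
remainders.
\item Those with two packets have order $\varpi-\vartheta(j+1)$. Up to
remainders, we may freeze $U$ at $t=0$ and replace $\psi_{i,l}$ by its leading
part. What is left is $\p_t^j|_{t=0}$ of
\[
\tfrac{m(m+1)}2U_0^{m-1}\bar U_0^m\Psi^2+m(m+1)U_0^m\bar U_0^{m-1}|\Psi|^2
+\tfrac{m(m-1)}2U_0^{m+1}\bar U_0^{m-2}\bar\Psi^2,
\]
where $\Psi=\sum_le_l\psi_le^{-i\omega_lt}$.
\end{itemize}
In the last expression, the multiples of $e_l$ with $l\ne0$ go into
$\psi_{j+1,l}$. The rest of the first term is exactly
$\varrho^{\varpi-\vartheta}\sum_{l\ge1}g_l(x/\varrho)e^{-2i\omega_lt}$, which
gives $G_{j+1}$. The rest of the second and third terms carries the phases
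$e^{i\phi}$ and $e^{2i\phi}$. This proves \eqref{form}.

\textbf{Step 4. Solving the conditions.} By nonstationary phase, the oscillating
terms of \eqref{form} have moments $O(\varrho^\infty)$. With Lemma \ref{map} we
obtain, for $\varpi_{j,n}\le\varpi$,
\[
\varrho^{\varpi_{j,n}-\varpi}D_{j,n}=D^0_{j,n}+\mc M_n(G_j)+O(\varrho^\eta).
\]
The map $(g_l)\mapsto(G_j)$ is invertible by Vandermonde's formula. The $\mc M_n$
are linearly independent on radial functions supported in $1<r<2$. We can thus
restrict $(g_l)$ to a finite dimensional space on which the main term is an
invertible affine map. The error is continuous in $(g_l)$, and its bound is
uniform on bounded sets. For small $\varrho$, Brouwer's theorem gives a zero.
\end{proof}

\section{Linear estimates}\label{s:lin}

\subsection{Weights and symbols}

Define $R_1=\tau^{1/(\kappa\alpha)}\gg R$ and
\begin{gather*}
\ell=(R^2+r^2)^{1/2},\qquad s=R\eps(R)+|r-R|,\qquad
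\Lambda=\ell^{-\kappa}+\tau^{-1/\alpha},\qquad
\Lambda_\xi=(\Lambda^2+|\xi|^2)^{1/2},\\
g=\tau^{-2}\Lambda^{-\alpha},\qquad
w=\Lambda^{\alpha-2}s^{-2}+\Lambda^\alpha(R-r)_+/R+g,\qquad
\|z\|_g=\|g^{1/2}z\|.
\end{gather*}
Since $\kappa>1$, for some $c>0$,
\begin{equation}\label{weights}
s\Lambda\ge\tau^{-c},\qquad s\les\ell,\qquad\Lambda^{\alpha-1}\les R/\tau,\qquad
\Lambda^{\alpha-2}\ell^{-2}\les g\le\tau^{-1},\qquad w\les\Lambda^\alpha .
\end{equation}

We write $\mathfrak a\in S(\mathsf m)$ if
$|\p_x^\beta\p_\xi^{\beta'}\mathfrak a|\les
\mathsf m\,s^{-|\beta|}\Lambda_\xi^{-|\beta'|}$, uniformly in $\tau$. The metric
$s^{-2}dx^2+\Lambda_\xi^{-2}d\xi^2$ and the weights above are slowly varying and
temperate, uniformly in $\tau$. Indeed, if $|x-x'|\le s(x)/2$, the spatial
weights at $x$ and $x'$ are comparable. Otherwise
$\Lambda(x)|x-x'|\gtrsim\tau^{-c}$, so powers of $\tau^{-1}$ are bounded by
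powers of the dual distance.

We may therefore use the Weyl calculus \cite[\S18.5--18.6]{Hor},
\cite[Ch.~2]{Ler}, in the following form.
\begin{itemize}
\item Compositions and changes of quantization have their usual expansions. Each
order gains the factor $(s\Lambda_\xi)^{-1}\le\tau^c$.
\item A symbol in $S(\mathsf m_1\mathsf m_2)$ defines a bounded form on the
Sobolev spaces $H(\mathsf m_1)\times H(\mathsf m_2)$.
\item A nonnegative matrix symbol in $S(\mathsf m^2)$ defines a form bounded
below by $-o(1)\|\cdot\|^2_{H(\mathsf m)}$ (G\aa rding's inequality).
\end{itemize}

We write $\mathfrak a\in S^\flat(\mathsf m)$ if, in addition,
$\p_x\mathfrak a\in S(\mathsf m/\ell)$. In a composition of such symbols, the
term of order $j\ge1$ contains an $x$ derivative. It therefore gains
\begin{equation}\label{gain}
(\ell\Lambda_\xi)^{-1}(s\Lambda_\xi)^{1-j}.
\end{equation}
The same holds for the remainder, as one sees by expanding further and using
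$s/\ell\ge\tau^C$.

Fix a smooth radial $\omega_\sharp$ with positive definite Hessian, equal to
$\omega$ for $|\xi|\ge1$. For a small $\delta>0$ to be chosen, put
\[
\omega_1=(\delta\Lambda)^\alpha\omega_\sharp\big(\xi/(\delta\Lambda)\big)
\in S^\flat(\Lambda_\xi^\alpha),\qquad A_0=A-\Op(\omega_1).
\]
Constants may depend on $\delta$ unless stated otherwise.

\subsection{The modulated operator}

Let $U_1=\chi(r/R_1)U$ and $f=|U_1|^{2m}$. Given radial vector fields $k,\bj$
and a real function $W$, set
\[
v=\nabla_\xi\omega_1(k)-\bj,\quad\Theta=W+v\cdot k-\omega_1(k)-f,\quad
D_t=\p_t+v\cdot\nabla,\quad\mc D=D_t+\tfrac12\dv v-i\Theta .
\]

\begin{lemma}\label{gauge}
There are $y_0>0$ and $k,\bj,W,\tilde\phi$, independent of $\delta$, with the
following properties for small $\delta$.
\begin{enumerate}
\item[(a)] $k\in S^\flat(\Lambda)$, $v\in S^\flat(\Lambda^{\alpha-1})$ and
$f,\Theta\in S^\flat(\Lambda^\alpha)$. Moreover,
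\[
\tau D_tk\in S(\Lambda),\qquad W,\ \tau D_tW\in S(w),\qquad
\bj,\ \tau D_t\bj\in o(1)S\big((\Lambda^{\alpha-2}w)^{1/2}\big).
\]
\item[(b)] In $\mc Z=\{y\ge-y_0,\ r\le R_1\}$ we have $|k|\approx\Lambda$,
$k=\nabla\tilde\phi$ and $\Theta=D_t\tilde\phi$. Outside $\mc Z$ we have
$w\approx\Lambda^\alpha$.
\item[(c)] $W\gtrsim w$ for $r\le R$. For $|y|\le y_0$,
$W=r^{-\kappa\alpha}\eps F(0)Q''/Q+O\big((|y|+o(1))w\big)$.
\item[(d)] $\tilde\phi=\phi$ on the support of $U$, and $\mc DU=O(\tau^\infty)$
for $r\le R_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $y\ge-2y_0$ and $r\le2R_1$ define
\begin{gather*}
\tilde\phi=\phi_0+r^{1-\kappa}\big(X|_{y=0}+\chi_+(Y/L)(X-X|_{y=0})\big),\\
\tilde\bj\sim-\chi_+(Y/L)\sum_{l\ge1}(-1)^l\bj_l,\qquad
\tilde W=\tilde\phi_t+\omega(\nabla\tilde\phi)+|U|^{2m}.
\end{gather*}
With $\chi_1=\chi_+(y/y_0)$ and $\chi_2=\chi(r/R_1)$, take
\[
k=\chi_1\chi_2\nabla\tilde\phi,\qquad\bj=\chi_1\chi_2\tilde\bj,\qquad
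W=\chi_1\chi_2\tilde W+(1-\chi_1)R^{-\kappa\alpha}.
\]
Then (b) holds by definition, and (d) follows from \eqref{flux} and
$\mc C=O(r^\infty)$.

Let $\mc S$ be the class of functions whose $(\p_L,\eps\langle Y\rangle\p_y)$
derivatives of all orders are bounded. In this region
$r^{-\kappa}\approx\Lambda$ and $\eps\langle Y\rangle\approx s/\ell$. Hence
$\mc S\subset S(1)$, while smooth functions of $y$ and elements of
$\eps\langle Y\rangle\mc S$ lie in $S^\flat(1)$. Also
$\eps^{1/m}\chi_+(Y/L)\mc P\subset o(1)\mc S$.

The leading terms in \eqref{BX} contain no power of $L$. Using \eqref{BX},
\eqref{flux} and Lemma \ref{layer}(a), we find
\[
r^\kappa\p_r(\tilde\phi-\phi_0),\ \ r^{\kappa\alpha}|U|^{2m},\ \
r^\lambda\tilde\bj\ \in\eps\langle Y\rangle\mc S,\qquad
r^\lambda\tilde\bj\in o(1)\eps^{1/2}\langle Y\rangle^{-1}\mc S .
\]
Let $\bar w(Y)$ be a symbol comparable to $\langle Y\rangle^{-2}+Y_-$. Then
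\[
r^{\kappa\alpha}\tilde W\in\eps F(0)Q''/Q
+\eps\bar w\big(\eps\langle Y\rangle\mc S+o(1)\mc S\big).
\]
For $Y\ge0$ this follows from $\mc B=O(r^\infty)$ and \eqref{Lj}. For $Y\le1$,
write $\tilde W$ as $|U|^{2m}-f_0$, plus $D_t^0(\tilde\phi-\phi_0)$, plus a term
quadratic in $\p_r(\tilde\phi-\phi_0)$. The last two terms lie in
$o(1)r^{-\kappa\alpha}\eps\mc S$, and $Q^{2m}-Y=Q''/Q$.

We have $r^{-\kappa\alpha}\eps\bar w\approx w-g$, and $Q''/Q\gtrsim\bar w$ for
$Y\le0$. This gives (c) for small $y_0$. By \eqref{fields} and $P(0)=0$, in
$\mc Z$ the field $\tau D_t$ is a combination of $\p_L$ and
$\eps\langle Y\rangle\p_y$ with coefficients in $\mc S$. Outside $\mc Z$ we have
$s\approx\ell$, and all the bounds are stable under $\tau\p_t$ and $\ell\p_x$.
This proves (a).
\end{proof}

Put $M=A+f-\Op(v\cdot\xi-\Theta)$ and
$\mc Vz=2m|U_1|^{2m-2}U_1\Re(\bar U_1z)$. Then
\begin{equation}\label{rewrite}
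i\p_t-A-N'(U_1)=i\mc D-M-\mc V .
\end{equation}
With $\zeta=\xi-k$, Taylor's formula gives $M=\Op(\mathfrak p)+A_0$, where
\[
\mathfrak p=G\zeta\cdot\zeta+\bj\cdot\zeta+W\in S^\flat(\Lambda_\xi^\alpha),
\qquad G=\int_0^1(1-\theta)\nabla_\xi^2\omega_1(k+\theta\zeta)\,d\theta .
\]
Since $-1<\alpha-2<0$, we have $G\in S^\flat(\Lambda_\xi^{\alpha-2})$, and
$G\ge c\Lambda_\xi^{\alpha-2}$ with $c$ independent of $\delta$. Let
$D_k=\Op(\zeta)$ and
\[
\mc N(z)^2=\|\Op(\Lambda_\xi^{\alpha/2-1})D_kz\|^2+\int w|z|^2 .
\]

\begin{lemma}\label{forms}
(a) Let $G'\in S(\Lambda_\xi^{\alpha-2})$,
$\bj'\in S((\Lambda^{\alpha-2}w)^{1/2})$ and $W'\in S(w)$. Then
$|\langle\Op(G'\zeta\cdot\zeta+\bj'\cdot\zeta+W')z,z\rangle|\les\mc N(z)^2$.

(b) Let $\mathfrak a\in S(\Lambda_\xi^{\alpha/2})$. If $|\zeta|\gtrsim\Lambda$ or
$w\gtrsim\Lambda^\alpha$ at each point of its support, then
$\|\Op(\mathfrak a)z\|\les\mc N(z)$.
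\end{lemma}

\begin{proof}
For (a), write
\[
\bj'\cdot\zeta=\frac{\Lambda^2\bj'}{\Lambda^2+|\zeta|^2}\cdot\zeta
+\frac{\bj'\cdot\zeta}{\Lambda^2+|\zeta|^2}|\zeta|^2 .
\]
This reduces us to $\bj'\in S(\Lambda_\xi^{\alpha/2-1}w^{1/2})$. Now factor out
$D_k$. Each correction replaces a factor $\zeta$ by $s^{-1}$, and
$\Lambda_\xi^{\alpha/2-1}s^{-1}\le w^{1/2}$. For (b), write
$\mathfrak a=\mathfrak a'\cdot\zeta+\mathfrak a''$ with
$\mathfrak a'\in S(\Lambda_\xi^{\alpha/2-1})$ and $\mathfrak a''\in S(w^{1/2})$,
and argue in the same way.
\end{proof}

\begin{lemma}[Low frequencies]\label{low}
We have $|\langle A_0z,z\rangle|\le(C\delta^\alpha+o(1))\mc N(z)^2$ with $C$
independent of $\delta$. The forms of $[\mc D,A_0]$ and $i[A_0,g]$ are
$O(\tau^{-1}\mc N(z)^2)$.
\end{lemma}

\begin{proof}
Fix $c_0$ with $|k|\ge4c_0\Lambda$ in $\mc Z$. Take $\delta<c_0$ and let
$\Pi_0=\Op(\chi(|\xi|/c_0\Lambda))$. Composing $A$ with an operator in right
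quantization multiplies its symbol by $\omega$. Also $\omega=\omega_1$ for
$|\xi|\ge\delta\Lambda$. Hence $A_0\Op(\mathfrak a)=O(\tau^\infty)$ whenever
$\mathfrak a$ vanishes for $|\xi|\le c_0\Lambda$. Each of the three operators
$T$ in the statement therefore equals $\Pi_0T\Pi_0+O(\tau^\infty)$. By Lemma
\ref{forms}(b), $\|\Lambda^{\alpha/2}\Pi_0z\|\les\mc N(z)$, uniformly in
$\delta$. It remains to bound $\Lambda^{-\alpha/2}T\Lambda^{-\alpha/2}$ on
$L^2$.

The kernel of $A_0$ is $\mu^{d+\alpha}\mc K(\mu(x-x'))$, where
$\mu=\delta\Lambda(\frac{x+x'}2)$. Here $\mc K$ is the inverse Fourier transform
of $\omega-\omega_\sharp$, a symbol of order $-d-\alpha$. So the kernel is
bounded by $C\mc K_0$, with $\mc K_0=(\mu^{-1}+|x-x'|)^{-d-\alpha}$. Since
$|v|\les R/\tau$ and $|\nabla v|\les1/\tau$, the kernel of $[\mc D,A_0]$ is
\[
O\big((\tau^{-1}+|\Theta(x)-\Theta(x')|)\,\mc K_0\big).
\]
The commutator with $g\in S^\flat(\Lambda^\alpha)$ is handled like the term with
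$\Theta$. Primes will denote weights at $x'$, and we may assume $\ell\le\ell'$.

Suppose $|x-x'|\le\ell'/2$. Then the weights at $x,x'$ are comparable, and we
use Schur's test. We have $\int\mc K_0\,dx'\les\delta^\alpha\Lambda^\alpha$,
uniformly in $\delta$. Since $\alpha>1$, we also have
\[
\Lambda^\alpha\ell^{-1}\int|x-x'|\mc K_0\,dx'\les\Lambda^{2\alpha-1}/\ell
\les\Lambda^\alpha/\tau .
\]

Suppose $|x-x'|>\ell'/2$. Then $\mc K_0\les\ell'^{-d-\alpha}$, and
\[
(\Lambda\Lambda')^{-\alpha/2}\mc K_0\les
\tau^{c\alpha}(\ell\ell')^{\alpha/2}(\ell+\ell')^{-d-\alpha}.
\]
This kernel has norm $o(1)$ by Schur's test. Because $\kappa\alpha<d$, the
weighted term with $\Theta$ is bounded by
$(\Lambda/\Lambda')^{\alpha/2}\ell'^{-d-\alpha}\les(\ell\ell')^{-(d+\alpha)/2}$.
Its Hilbert--Schmidt norm is $O(R^{-\alpha})$, and $R^{-\alpha}\le\tau^{-1}$.
\end{proof}

The operator $M$ nearly annihilates $U_*=\chi(r/2R)U$, so it cannot control
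$\mc N$. We use instead
\[
\tn z^2=\inf_{\theta\in\mathbb C}
\big(\mc N(z-\theta U_*)^2+\|\theta U_*\|_g^2\big).
\]

\begin{lemma}[Upper bounds]\label{upper}
Let $T$ be one of the symmetric operators $M$, $\tau[\mc D,M]$, $i\tau[M,g]$.
Then
\[
|\langle Tz,z\rangle|\les\mc N(z)^2,\qquad\|g^{-1/2}TU_*\|\les\|U_*\|_g .
\]
Consequently $|\langle Tz,z\rangle|\les\tn z^2$.
\end{lemma}

\begin{proof}
For the first bound, Lemma \ref{low} allows us to replace $M$ by
$\Op(\mathfrak p)$. We check the hypotheses of Lemma \ref{forms}(a). They are
clear for $\mathfrak p$ itself.

By \eqref{gain} with $j=3$ and \eqref{weights}, the symbol of
$[\mc D,\Op(\mathfrak p)]$ is $\mathsf H\mathfrak p$ modulo $\tau^{-1}S(w)$,
where
\[
\mathsf H=D_t-\nabla_x(v\cdot\xi-\Theta)\cdot\nabla_\xi .
\]
In $\mc Z$, Lemma \ref{gauge}(b) gives $\p_i\Theta=D_tk_i+\p_iv\cdot k$. This
yields the cancellation
\[
\mathsf H\zeta_i=-\p_iv\cdot\zeta .
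\]
Outside $\mc Z$ there is an additional term in $\tau^{-1}S(\Lambda)$, which is
allowed because $w\approx\Lambda^\alpha$ there. Since $G$ is a function of
$(\Lambda,k,\xi)$, we have $\mathsf HG\in\tau^{-1}S(\Lambda_\xi^{\alpha-2})$.
Lemma \ref{gauge}(a) controls $\mathsf H\bj=D_t\bj$ and $\mathsf HW=D_tW$.

Modulo $\tau^{-1}S(w)$, the symbol of $i[\Op(\mathfrak p),g]$ is
$\nabla g\cdot(\nabla_\xi\omega_1(\xi)-\nabla_\xi\omega_1(k))$. It equals
$\bj'\cdot\zeta$ with
$\bj'\in S(g\Lambda^{\alpha-2}/\ell)\subset
\tau^{-1}S((\Lambda^{\alpha-2}w)^{1/2})$. This proves the first bound.

For the second, let $\theta(t,x)$ be radial and supported in $r\le4R$, with
bounded $(\tau\p_t,R\p_x)$ derivatives. Lemmas \ref{wkb}, \ref{match} and
\ref{gauge}(d) give
\[
M(\theta U)=m_\theta U+O(\tau^\infty),\qquad
m_\theta\sim-i\bj\cdot\nabla\theta+\sum_{j\ge2}(-i)^ja^{-1}[L_j,\theta]a .
\]
The function $m_\theta$ is supported in the support of $\nabla\theta$. By
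\eqref{Lj} it is $O(\Lambda^{\alpha-1}/R)=O(\tau^{-1})$. If $\theta$ is constant
for $r\le2R$, then $m_\theta$ and $\tau D_tm_\theta$ are
$O(\Lambda^{\alpha-2}R^{-2})=O(g)$. Apply this to $\theta_*=\chi(r/2R)$, to
$\tau D_t\theta_*$ and to $g\theta_*/g(t,0)$, and use
$\mc D(\theta U)=(D_t\theta)U+O(\tau^\infty)$. In all three cases we find
$TU_*=O(g|U|\mathbf 1_{r\le4R})+O(\tau^\infty)$, which suffices.
\end{proof}

\subsection{Coercivity}

\begin{lemma}\label{coer}
For small $\delta$ there is $C_*$ such that
$\langle Mz,z\rangle+C_*\|z\|_g^2\gtrsim\tn z^2$ for all radial $z$.
\end{lemma}

\begin{proof}
\textbf{Step 1. Reduction.} Assume first that
$\int_0^1e^{-i\tilde\phi}z\,dY=0$. We show that
\begin{equation}\label{coer1}
\langle Mz,z\rangle\ge c\,\mc N(z)^2-C\|z\|_g^2 .
\end{equation}
Since $G$ is symmetric, the first order terms in $D_k\cdot\Op(G)D_k$ cancel. By
\eqref{gain}, its symbol is $G\zeta\cdot\zeta$ modulo
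$S(\Lambda^{\alpha-2}/(s\ell))\subset S((wg)^{1/2})$. Put
\[
\mc Q=\langle\Op(G)D_kz,D_kz\rangle+\int W|z|^2 .
\]
Lemmas \ref{gauge}(a), \ref{forms}(a) and \ref{low} give
\[
|\langle Mz,z\rangle-\mc Q|\le(C\delta^\alpha+o(1))\mc N(z)^2
+C_\delta\,\mc N(z)\|z\|_g .
\]
Let $\eta_2\ll\eta_1\ll\delta$, $\chi_3=\chi(y/\eta_2)$ and
$I=\int w|\chi_3z|^2$. For $y\ge\eta_2$ we have $w\le C_{\eta_2}g$.
G\aa rding's inequality and Lemma \ref{gauge}(c) give
\begin{equation}\label{Q1}
\mc Q\ge c\,\mc N(z)^2-CI-C_{\eta_2}\|z\|_g^2,
\end{equation}
with $c,C$ independent of $\delta,\eta_1,\eta_2$.

\textbf{Step 2. The layer.} Let $\pi=\chi(|\zeta|/\eta_1\Lambda)$ and
$\Pi=\Op(\pi)$. This operator preserves radial functions. With
$G_0=\frac12\nabla_\xi^2\omega_1(k)$ we have
$G\ge\pi^2G_0-C_\delta\eta_1\Lambda_\xi^{\alpha-2}$. Moreover,
$[\Pi,D_k]\in\Op S(\ell^{-1})$. Write $\approx_*$ for equality up to
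\[
\big(C_\delta\eta_1+C_{\eta_1}\eta_2^{1/2}+o(1)\big)\mc N(z)^2
+C_{\eta_2}\|z\|_g^2,
\]
and use $\ge_*$ in the same sense. G\aa rding's inequality yields
\[
\langle\Op(G)D_kz,D_kz\rangle\ge_*
\langle G_0D_k(\chi_3\Pi z),D_k(\chi_3\Pi z)\rangle .
\]
By Lemma \ref{forms}(b), $\|\Lambda^{\alpha/2}(1-\Pi)z\|\le C_{\eta_1}\mc N(z)$.
On the support of $\chi_3$ we have $w\les\eta_2\Lambda^\alpha$. Therefore
\[
\int W|z|^2\ge_*\int W|\chi_3\Pi z|^2,\qquad
I\approx_*\int w|\chi_3\Pi z|^2 .
\]
Set $\psi(Y)=e^{-i\tilde\phi}\chi_3\Pi z$. We freeze the coefficients and the
Jacobian at $r=R$, and use Lemma \ref{gauge}(c) and the definition of $\eps$.
This gives
\[
\mc Q\ge_*\mc J\int\Big(|\psi'|^2+\frac{Q''}Q|\psi|^2\Big)dY,\qquad
\mc J=|\mathbb S^{d-1}|\,b^{-1}F(0)R^{d-\kappa\alpha}\eps(R)^2 .
\]
By our assumption on $z$,
\[
\mc J\Big|\int_0^1\psi\,dY\Big|^2\les\eps(R)\|\Lambda^{\alpha/2}(1-\Pi)z\|^2
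=o(1)\mc N(z)^2 .
\]
Lemma \ref{layer}(c) now gives $\mc Q\ge_*cI$, with $c$ independent of
$\delta,\eta_1,\eta_2$. Combine this with \eqref{Q1}, and choose $\delta$,
$\eta_1$, $\eta_2$, $\tau_0$ small in this order. This proves \eqref{coer1}.

\textbf{Step 3. The remaining direction.} Any radial $z$ can be written as
$z'+\theta U_*$ with $z'$ as in Step 1. By \eqref{coer1} and Lemma \ref{upper},
\[
\langle Mz,z\rangle\ge c\,\mc N(z')^2-C\|z\|_g^2-C\|\theta U_*\|_g^2 .
\]
On the shell $\eta<y<2\eta$ we have $g\les\eta^2w$ and
$|U|^2\approx\eta^{1/m}R^{-2\gamma}$. Integrating $g|\theta U_*|^2=g|z-z'|^2$
over this shell gives
\[
\|\theta U_*\|_g^2\les\eta^{-1-1/m}\|z\|_g^2+\eta^{1-1/m}\mc N(z')^2 .
\]
Since $m>1$, a small fixed $\eta$ completes the proof.
\end{proof}

\subsection{The energy estimate}

\begin{proof}[Proof of Proposition \ref{linear}]
By Lemmas \ref{upper} and \ref{coer},
\[
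\mc E(z):=\langle(M+\mc V)z,z\rangle+C_*\|z\|_g^2\approx
\tn z^2+\langle\mc Vz,z\rangle .
\]
Thus $\mc E^{1/2}$ is a real Hilbert norm on radial functions, and
$\tau^C\|z\|\les\mc E(z)^{1/2}\les\tau^{-C}\|z\|_{H^1}$. By \eqref{rewrite},
\[
i\mc Dz=(M+\mc V)z+\mc F_1,\qquad\mc F_1=\mc F+(N'(u_a)-N'(U_1))z .
\]
Since $\mc D-\p_t$ is antisymmetric,
\begin{align*}
\frac{d\mc E}{dt}={}&\langle[\mc D,M+\mc V]z,z\rangle
+C_*\Big(\int(D_tg)|z|^2+\langle i[M,g]z,z\rangle
-2\langle gz,i\mc Vz\rangle\Big)\\
&+O\big(\mc E(z)^{1/2}\mc E(i\mc F_1)^{1/2}\big).
\end{align*}
The commutators with $M$ are $O(\mc E/\tau)$ by Lemma \ref{upper}. We have
$|D_tg|\les g/\tau$. Since $fg\les\tau^{-2}$,
\[
|\langle gz,i\mc Vz\rangle|\les\tau^{-1}\|z\|_g\langle\mc Vz,z\rangle^{1/2}.
\]
A direct computation gives
\[
\langle[\mc D,\mc V]z,z\rangle=-m\langle(\dv v)\mc Vz,z\rangle
+O\Big(\int|U_1|^{2m-1}|\mc DU_1||z|^2\Big).
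\]
The last weight is $O(\tau^\infty)$ for $r\le R_1$. For $r\ge R_1$ it is
$O(\tau^{-2})=O(g/\tau)$, by \eqref{Ubound}.

It remains to treat $N'(u_a)-N'(U_1)$. For $r\le R_1$ its coefficients are
$O(\tau^\infty)$, because $h$ is flat. For $r\ge R_1/2$ they are $O(\tau^{-1})$,
with gradients $O(\tau^{-1-1/\alpha})$. By interpolation, they act with norm
$O(\tau^{-1})$ for
\[
\|z\|_*=\|(\tau^{-2/\alpha}-\Delta)^{\alpha/4}z\|.
\]
In this region $w\approx\Lambda^\alpha\approx\tau^{-1}$ and $U_*=0$. The
calculus gives $\mc E(z')^{1/2}\les\|z'\|_*$ for $z'$ supported there, and Lemma
\ref{forms}(b) gives $\|(1-\chi(2r/R_1))z\|_*\les\tn z$. Altogether,
\[
\Big|\frac d{dt}\mc E^{1/2}\Big|\le\frac C\tau\mc E^{1/2}
+C\tau^{-C}\|\mc F\|_{H^1},
\]
and Gronwall's lemma finishes the proof.
\end{proof}

\section{Nonlinear estimates}\label{s:nl}

\subsection{Closing the bootstrap}

Equation \eqref{eq} is locally well-posed in the algebra $H^n$, $n>d/2$, and
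higher regularity persists while the solution is bounded. Take $t_1<0$ and solve
backward with $u(t_1)=u_a(t_1)$. Then $z=u-u_a$ satisfies
\[
i\p_tz=Az+V_1z+V_2\bar z+\mc F,\qquad V_1=(m+1)|u_a|^{2m},\quad
V_2=m|u_a|^{2m-2}u_a^2 .
\]
Here $\mc F$ contains the error of $u_a$ and the terms at least quadratic in
$z$. Fix an integer $n>d/2$ and a large $\mu$, and assume on $[t,t_1]$ that
\begin{equation}\label{boot}
\|z\|_{H^n}\le\tau^\mu .
\end{equation}
Below, the exponents $C$ depend on $n$ but not on $\mu$, and no constant depends
on $t_1$.

We have $\|\mc F\|_{H^n}\les\tau^{2\mu-C}$. Proposition \ref{linear} gives
$\|z\|\les\tau^{2\mu-C}$. Interpolation with \eqref{boot} then gives
$\|z\|_{H^{n-1}}\les\tau^{\mu+\mu/n-C}$.

For the top derivatives set
\[
\mc E_n=\|\langle D\rangle^nz\|^2
+\alpha\Re\int V_2\big(\overline{\langle D\rangle^{n-\alpha/2}z}\big)^2 .
\]
The derivative of the first term contains
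$2\Im\int V_2(\overline{\langle D\rangle^nz})^2$. Since
$\alpha A-\langle D\rangle^\alpha$ is bounded, the derivative of the second term
contains the same quantity with the opposite sign. The top order term with $V_1$
vanishes because $V_1$ is real. Every other quadratic term gains at least one
derivative, from a commutator or from $\alpha>1$. Hence
\[
|\mc E_n'|+\big|\mc E_n-\|z\|_{H^n}^2\big|\les
\tau^{-C}\|z\|_{H^n}\big(\|z\|_{H^{n-1}}+\|\mc F\|_{H^n}\big)
\les\tau^{2\mu+\mu/n-C}.
\]
Take $\mu$ large and then $\tau_n$ small. Integration from $t_1$ improves
\eqref{boot} by a factor $\frac12$ for $\tau\le\tau_n$. So the solution exists
on $[-\tau_n,t_1]$ and satisfies \eqref{boot} there.

\subsection{Proof of Theorem \ref{main}}

Let $t_1\to0^-$. The solutions above are bounded in $H^n$, locally uniformly on
$[-\tau_n,0)$, and the equation bounds their time derivatives. A diagonal
subsequence converges weakly, and locally uniformly, to a radial solution $u$.
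It satisfies \eqref{boot} on $[-\tau_n,0)$ for each $n>d/2$. By persistence of
regularity, $u\in C([-\tau_0,0);H^\infty)$. Finally
$\|u-u_a\|_{L^\infty}\to0$, so $u$ has the asymptotics of $u_a$. \qed

\section{Appendix}

\begin{lemma}[The layer]\label{layer}
Let $m\ge2$. The equation $Q''=(Q^{2m}-Y)Q$ has a positive solution on $\R$ with
the following properties.
\begin{enumerate}
\item[(a)] $Q\sim Y^{1/2m}(1+\sum_{j\ge1}c_jY^{-3j})$ at $+\infty$, and
$Q=c\operatorname{Ai}(-Y)(1+O(|Y|^{-\infty}))$ at $-\infty$.
\item[(b)] For $g\in\n^{-1/m}\mc I$, the equation $-Q^{-2}(Q^2B')'+2mQ^{2m}B=g$
has a solution $B\in\n^{-1-1/m}\mc I$.
\item[(c)] For $\psi\in C_c^\infty(\R)$,
\[
\int\Big(|\psi'|^2+\frac{Q''}Q|\psi|^2\Big)+\Big|\int_0^1\psi\Big|^2\gtrsim
\int(\langle Y\rangle^{-2}+Y_-)|\psi|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Glue $\operatorname{Ai}(-Y)/\operatorname{Ai}(0)$ for $Y\le0$ to
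$(1+Y)^{1/2m}$ for $Y\ge0$. The corner is concave, since
$-\operatorname{Ai}'(0)/\operatorname{Ai}(0)>\frac12$, so this is a
supersolution. For $Y_0>1$, the function
$(Y_0-1)^{1/2m}\sin(Y-Y_0)\mathbf 1_{[Y_0,Y_0+\pi]}$ is a subsolution below it.
The maximal solution below the supersolution is therefore positive, and
$Q^{2m}=Y+O(1)$ at $+\infty$.

The equation determines the $c_j$ recursively. The difference $e$ between $Q$
and a long partial sum is bounded. It solves $-e''+Ve=O(Y^{-n})$, with $V\ge Y$
for large $Y$. The maximum principle gives $e=O(Y^{-n})$, and the equation
controls the derivatives. At $-\infty$, $Q$ is a decaying solution of Airy's
equation with the rapidly decaying perturbation $Q^{2m}$. This gives the second
expansion.

(b) At $+\infty$ the term $2mQ^{2m}B\sim2mYB$ dominates, so there is a formal
solution. After subtracting an asymptotic sum of it, we may assume that $Qg$ is
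a Schwartz function. The operator $-\p_Y^2+Q''/Q+2mQ^{2m}$ is positive, and its
potential is a symbol comparable to $|Y|$ at infinity. It is thus invertible on
the Schwartz space, and we let $QB$ be the preimage of $Qg$. The identity
$B'=Q^{-2}\int_{-\infty}^YQ^2(2mQ^{2m}B-g)$ gives polynomial bounds at
$-\infty$.

(c) With $\theta=\psi/Q$, the first integral equals $\int Q^2|\theta'|^2$. So
the left side controls $|\theta(0)|^2$. For $Y\ge0$ we have
$Q^2\approx\langle Y\rangle^{1/m}$, with $1/m<1$. Hardy's inequality then
controls $\int_0^\infty\langle Y\rangle^{-2}|\psi|^2$. To conclude, use
$Q''/Q\ge-C\langle Y\rangle^{-2}$ for $Y\ge0$ and
$Q''/Q\gtrsim\langle Y\rangle$ for $Y\le0$.
\end{proof}

\begin{lemma}[Linearized flow]\label{acoustic}
Let $\rho_0=f_0^{1/m}$, $\mu\in\R$, and let $g_1,g_2\in\mc O[L]$ be real
functions of $(L,y)$. The system
\[
D^0_t\dot\phi+2mf_0\dot B=r^{\mu-\kappa\alpha}g_1,\qquad
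D_t^0\dot B+\frac{\dv(\rho_0\omega''\nabla\dot\phi)}{2\rho_0}
=\frac{r^{\mu-b}g_2}y
\]
has a real solution $\dot\phi=r^{\mu+1-\kappa}X$, $\dot B=r^\mu B$ with
$X,\p_yX,yB\in\mc O[L]$.
\end{lemma}

\begin{proof}
Suppose first that the $g_i$ do not depend on $L$, and let $\mu$ be complex.
Eliminating $\dot B$ and using \eqref{fields}, we get
\[
y\mathfrak aX''+\mathfrak bX'+\mathfrak cX=g\in\mc O,\qquad
\mathfrak a=-\Gamma/(myF).
\]
The coefficients are analytic on $[0,1]$ and polynomial in $\mu$. The only
singular points are $0$ and $y_s$.

At $0$ we have $\mathfrak a(0)=\mathsf c(0)=m\mathfrak b(0)$. For some analytic
$e\ne0$ the equation therefore reads
$(y^{1/m}eX')'=y^{1/m-1}e(g-\mathfrak cX)/\mathfrak a$. Integration from $0$
gives a Volterra equation. For each value of $X(0)$ it has a solution, entire in
$\mu$, and iteration shows that $X,X'$ have expansions as in $\mc O$.

At $y_s$, the function $\mathfrak b(y_s)$ is affine in $\mu$, with slope
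\[
2y_s\Big(\frac{PK^{\alpha-1}}{myF}+\frac{\mathsf c}{b(1-y)}\Big)\Big|_{y=y_s}>0 .
\]
Frobenius' method gives, for each value of $X(y_s)$, an analytic solution which
is meromorphic in $\mu$. It extends to $(0,1]$.

The two families can be matched meromorphically in $\mu$, unless the Wronskian
of the two homogeneous solutions vanishes identically. In that case there would
be nonzero real homogeneous solutions, regular at both points, for arbitrarily
negative $\mu$. For such a solution consider
\[
\mathfrak E(t)=\int_{0<y<y_s}\rho_0\big(\omega''\dot\phi_r^2+4mf_0\dot B^2\big)dx .
\]
It is finite, because the integrand is $O(y^{1/m-1})$. The energy flux relative
to the fluid is $4m\rho_0\omega''f_0\dot B\dot\phi_r$. It vanishes at $y=0$, and
it is bounded by the energy density times the sound speed
$(mf_0\omega'')^{1/2}$. The surface $y=y_s$ moves inward at exactly this speed
relative to the fluid. Hence $\mathfrak E'\le C\mathfrak E/\tau$, with $C$
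independent of $\mu$. By scaling, $\mathfrak E$ is a multiple of
$\tau^{2\mu/b+C'}$, with $C'$ also independent of $\mu$. For very negative $\mu$
this forces $\mathfrak E=0$, and so $X=0$, a contradiction.

We thus have a meromorphic family of solutions $(\dot\phi_\mu,\dot B_\mu)$. For
sources with an additional factor $(\log r)^l$ at $\mu=\mu_0$, take the real
part of the residue at $\mu_0$ of
$l!(\mu-\mu_0)^{-l-1}(\dot\phi_\mu,\dot B_\mu)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{profile}]
Write
\[
|\phi_r|^{\alpha-1}=\frac{rV}{mb\tau},\qquad f=mH\,\omega(\nabla\phi),
\]
where $V,H$ are functions of $\xi=\log(r/R)$. Then $P=1-V/m$ and
$\Gamma=P^2-HV^2/q$. Put $X=1+V_\xi/V$ and $Z=qX+H_\xi/H$. The radial derivative
of the first equation in \eqref{euler}, and the second equation, become
\[
\lambda+PX=HVZ/q,\qquad q\lambda+PZ=V(X+d-1).
\]
We solve for $X,Z$ and use a time variable with $\dot\xi=\Gamma/V$. This gives
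\begin{equation}\label{ode}
\dot V=\frac{HV}q(dV-q\lambda)-P(\lambda+P),\qquad
\dot H=H\big[(d-1)P-\lambda-H((d-1)V-q\lambda)\big].
\end{equation}
This system is regular at $1/m=0$. Let
\[
V_*=\frac m{m+1},\qquad\lambda=\frac{dV_*-e}q,\qquad
\Pi=P((d-1)V-q\lambda)-\lambda V,\qquad\mathsf E=P-H(V-V_*).
\]
We shoot with $e\in[0,e_0]$, choosing first $e_0$ small and then $m$ large. In
this range $\kappa$ is close to $d/\alpha>1$, and $\kappa\alpha=q\lambda<d$.
Direct substitution gives
\begin{gather}
\dot V=\frac{P\Pi}V,\quad\dot H=\frac{H\Pi(V-qP)}{V^2},\quad
\dot\Gamma=-\frac{P^2\Pi(V+2-qP)}{V^2}\qquad\text{on }\Gamma=0,\label{sonic}\\
\dot{\mathsf E}=\frac{e\,\Gamma}{V-V_*}\qquad\text{on }\mathsf E=0.\label{Eline}
\end{gather}

\textbf{Part I. The sonic point.} Take $m=\infty$ and $e=0$, so that
$\lambda=d/q$. The hypothesis on $\alpha$ says exactly that
\[
\frac{d-1}2<\lambda<\frac d2 .
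\]
The root of $\Pi$ is then $V_-=q\lambda/(d-1-\lambda)>q$. It defines an
equilibrium $P_-$ on $\Gamma=0$. The Jacobian there has determinant
$q(d-b^2)/V_-^2<0$, so $P_-$ is a saddle.

Let $s_{\rm u},s_{\rm s}$ be its unstable and stable slopes. Since
$\p_H\dot V>0$, we have $s_{\rm s}<s_{\rm u}$, and the linearized flow increases
exactly the slopes in $(s_{\rm s},s_{\rm u})$. By \eqref{sonic}, it increases
the slope of $\Gamma=0$. So the unstable manifold is transversal to $\Gamma=0$.
Its left branch enters $\Gamma>0$ and its right branch enters $\Gamma<0$.

These facts persist for small $e$ and $1/m$. For finite $m$, $\Pi$ has a second
root $V_+$, with $V_+/m\to1-\lambda/(d-1)\in(0,1)$. At the corresponding
equilibrium $P_+$, the diagonal entries of the Jacobian are $O(1/m)$, while
$\p_H\dot V\approx m^2$ and $-\p_V\dot H\approx m^{-3}$. Hence $P_+$ is a focus
or a center.

\textbf{Part II. The left branch.} Take again $m=\infty$ and $e=0$. The product
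$J=HV$ equals $q/V_-<1$ at $P_-$, and
\[
\frac{\dot J}J=\frac{(d-\lambda)J-b}V+(d-1-\lambda)(1-J).
\]
Since $d-\lambda-b=d-1-2\lambda<0$, the inequality $J<1$ is preserved. The orbit
can then meet $\Gamma=0$ only where $q<V<V_-$. There \eqref{sonic} gives
$\dot\Gamma>0$, so $\Gamma>0$ is preserved as well. In this region
$\dot V\le\max(\Pi/V,-b)<0$, so the orbit reaches $V=0$ in finite time.

Near $V=0$ we have $-\dot V\approx1$ and $\dot J/J\le-c/V$. Hence
$J\les V^{c'}$ for some $c'>0$, and $\dot H/H=O(1+J/V)$ is integrable. The orbit
therefore crosses $V=0$ transversally, with $0<H<\infty$. This conclusion
persists for small $e$ and $1/m$.

\textbf{Part III. The right branch.} It starts in
\[
\Omega=\{V_-<V<m,\ \Gamma<0,\ \dot V>0,\ \mathsf E>0\}.
\]
For $q<V<m$ we have $\mathsf E>0$ on $\Gamma=0$, and
$\dot V\ge P(dV/q-b)>0$ on $\mathsf E=0$. So in this range the curve
$\mathsf E=0$ lies in $\{\Gamma<0,\ \dot V>0\}$. The orbit could reach three
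parts of $\p\Omega$.
\begin{itemize}
\item On $\Gamma=0$, with $V_-<V<V_+$, the flow points into $\Omega$ by
\eqref{sonic}.
\item The curve $\dot V=0$ lies in $\Gamma<0$ only for $V>V_+$, because $\dot V$
increases with $H$. There $\dot H<0$, by \eqref{sonic} and because $\dot H/H$
decreases with $H$. So the flow exits transversally.
\item On $\mathsf E=0$ the flow exits transversally if $e>0$, by \eqref{Eline}.
For $e=0$ this curve is invariant.
\end{itemize}
Let $\mathsf S_1$ and $\mathsf S_2$ be the sets of $e$ for which the orbit exits
through $\dot V=0$ and through $\mathsf E=0$, respectively. They are disjoint
and open in $[0,e_0]$.

If the orbit stays in the bounded set $\Omega$, then $V$ is monotone and the
orbit converges to an equilibrium. Monotonicity excludes $P_+$. The limit is
therefore $(m,0)$, a saddle with eigenvalues $\lambda/m$ and $-\lambda$. For
$e=0$ its stable manifold is $\mathsf E=0$, which is disjoint from $\Omega$.
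Hence $0\in\mathsf S_1$.

Now take $e=e_0$ and $m=\infty$, and suppose that the orbit stays in $\Omega$.
Since $\Pi/V\le\dot V\les V$ there, $V\to\infty$ in infinite time. The quantity
$J_1=H(V-1)=1-\mathsf E\in(0,1)$ satisfies
\[
\dot J_1/J_1=(d-1-d/q)(1-J_1)+e_0/q+O(1/V).
\]
It would thus grow exponentially, which is impossible. So the orbit crosses
$\mathsf E=0$ transversally, and $e_0\in\mathsf S_2$ for large $m$. By
connectedness, some $e\in(0,e_0)$ lies in neither set. For this $e$ the right
branch converges to $(m,0)$.

\textbf{Part IV. Regularity.} The stable direction at $(m,0)$ is neither
horizontal nor vertical, and invariant manifolds of analytic saddles are
analytic. The whole curve is thus an analytic graph $H(V)$ over $[0,m]$. The
function $H$ is positive, except for a simple zero at $V=m$.

Along the graph, $\Gamma$ and $\dot V$ vanish only at $V_-$ and $m$. These zeros
are simple, and elsewhere the two functions have opposite signs. So
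$d\xi/dV=\Gamma/(V\dot V)$ is analytic and negative on $(0,m]$. Near $0$ it
equals $-1/(bV)$ plus an analytic function. Normalize $\xi=0$ at $V=m$. Then
$1-y=e^{-b\xi}$ is an analytic diffeomorphism from $[0,m]$ to $[0,1]$. It
follows that
\[
K=\Big(\frac V{mb(1-y)}\Big)^{1/(\alpha-1)},\qquad
F=\frac{mHK^\alpha}{\alpha y}
\]
are analytic and positive on $[0,1]$. Finally,
$-r^{-\kappa}K\,dr-r^{-\kappa\alpha}(K^\alpha/\alpha+yF)\,dt$ is a closed form,
homogeneous of degree $1-\kappa\ne0$. It therefore has a primitive of the form
$r^{1-\kappa}\Phi(y)$, which is $\phi_0$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AC} T. Alazard, R. Carles, Loss of regularity for supercritical
nonlinear Schr\"odinger equations, Math. Ann. 343 (2009).
\bibitem{BHL} T. Boulenger, D. Himmelsbach, E. Lenzmann, Blowup for fractional
NLS, J. Funct. Anal. 271 (2016).
\bibitem{Bou} J. Bourgain, Problems in Hamiltonian PDE's, Geom. Funct. Anal.,
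Special Volume (2000).
\bibitem{Bre} Y. Brenier, Convergence of the Vlasov--Poisson system to the
incompressible Euler equations, Comm. PDE 25 (2000).
\bibitem{BCGS} K. Buck, A. Carballeira, J. G\'omez-Serrano, J. Shi, Blow-up for
energy supercritical defocusing nonlinear Schr\"odinger equations in dimensions
three, four and five, arXiv:2609.23685.
\bibitem{DSV} S. Dipierro, O. Savin, E. Valdinoci, All functions are locally
$s$-harmonic up to a small error, J. Eur. Math. Soc. 19 (2017).
\bibitem{GP} C. Gallo, D. Pelinovsky, On the Thomas--Fermi ground state in a
harmonic potential, Asymptot. Anal. 73 (2011).
\bibitem{GSWZ} Z. Guo, Y. Sire, Y. Wang, L. Zhao, On the energy-critical
fractional Schr\"odinger equation in the radial case, arXiv:1310.6816.
\bibitem{HM} S. Hastings, J. McLeod, A boundary value problem associated with
the second Painlev\'e transcendent and the Korteweg--de Vries equation, Arch.
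Ration. Mech. Anal. 73 (1980).
\bibitem{HS} Y. Hong, Y. Sire, On fractional Schr\"odinger equations in Sobolev
spaces, Commun. Pure Appl. Anal. 14 (2015).
\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential
Operators III}, Springer, 1985.
\bibitem{Hun} C. Hunter, On the collapse of an empty cavity in water, J. Fluid
Mech. 8 (1960).
\bibitem{JT} H. K. Jenssen, C. Tsikkou, Non-isentropic cavity flow for the
multi-d compressible Euler system, arXiv:2509.16435.
\bibitem{Kim} J. Kim, On smooth self similar solution to compressible Euler
equation with physical vacuum, arXiv:2608.30443.
\bibitem{KLS} K. Kirkpatrick, E. Lenzmann, G. Staffilani, On the continuum limit
for discrete NLS with long-range lattice interactions, Comm. Math. Phys. 317
(2013).
\bibitem{KS} C. Klein, C. Sparber, Numerical evidence for singularity formation
in defocusing fractional NLS in one space dimension, arXiv:2410.18047.
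\bibitem{KSM} C. Klein, C. Sparber, P. Markowich, Numerical study of fractional
nonlinear Schr\"odinger equations, arXiv:1404.6262.
\bibitem{Las} N. Laskin, Fractional Schr\"odinger equation, Phys. Rev. E 66
(2002).
\bibitem{Laz} R. Lazarus, Self-similar solutions for converging shocks and
collapsing cavities, SIAM J. Numer. Anal. 18 (1981).
\bibitem{Ler} N. Lerner, \emph{Metrics on the Phase Space and Non-Selfadjoint
Pseudo-Differential Operators}, Birkh\"auser, 2010.
\bibitem{Mer} F. Merle, Construction of solutions with exactly $k$ blow-up
points for the Schr\"odinger equation with critical nonlinearity, Comm. Math.
Phys. 129 (1990).
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, On blow up for
the energy super critical defocusing nonlinear Schr\"odinger equations, Invent.
Math. 227 (2022).
\bibitem{OAI} OpenAI, Stable self-similar blowup for a supercritical defocusing
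Schr\"odinger equation on the torus, preprint (2026), github.com/openai/math.
\end{thebibliography}
\end{document}
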